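# Sum-free subsets beyond the logarithmic barrier, via Hadamard powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every set of $n$ nonzero integers, with $n$ large, contains a sum-free subset of size at least
$$n/3+\exp\big(c(\log n/\log\log n)^{1/3}\big).$$
The best previous bound was $n/3+c\sqrt{\log n}$. The same method shows that Ruzsa's weighted cosine problem has polynomial order, and that Erdős–Szekeres products with distinct exponents grow faster than every power of $n$.

## 1. Introduction

Throughout, $c>0$ and all implied constants are absolute.

### Sum-free subsets

A set is *sum-free* if it contains no solution of $x+y=z$. Let $s(n)$ be the largest integer such that every set of $n$ positive integers has a sum-free subset of size $s(n)$.

Erdős [10] proved in 1965 that $s(n)\ge n/3$. He observed that
$$A_\theta=\{a\in A:\ a\theta \bmod 1\in(1/3,2/3)\}$$
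is sum-free for every $\theta$. Alon and Kleitman [1] obtained $(n+1)/3$, and Bourgain [6] obtained $(n+2)/3$. Bedert [2] proved $s(n)\ge n/3+c\log\log n$. The best bound so far, due to Han and Zhong [12], is
$$s(n)\ge n/3+c\sqrt{\log n}.$$
In the other direction, Eberhard, Green and Manners [9] proved $s(n)\le n/3+o(n)$, and Zhang [20] proved $s(n)\le n/3+O(n/\log n)$.

We show that $s(n)-n/3$ exceeds every power of $\log n$.

**Theorem 1.** *If $n$ is sufficiently large and $A$ is a set of $n$ nonzero integers, then*
$$\max_\theta|A_\theta|\ \ge\ \frac n3+\exp\left(c\Big(\frac{\log n}{\log\log n}\Big)^{1/3}\right).$$
*In particular, the same lower bound holds for $s(n)$.*

### Ruzsa's cosine problem

Chowla asked how negative a sum of $n$ cosines with distinct frequencies must become. Polynomial bounds were proved by Jin, Milojević, Tomon and Zhang [13] and by Bedert [3]. The current exponent is $1/4-o(1)$, due to Shankar [16].

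Ruzsa asked what happens when the coefficients may vary in $[0.99,1.01]$; see [15] and [3, §1]. Bedert's polynomial bounds allow a fixed finite set of coefficients. For Ruzsa's problem he records $c\log n$ as the best known bound. We obtain a polynomial bound for every bounded range.

**Theorem 2.** *Let $M\ge2$, let $A$ be a set of $n\ge1$ positive integers, and let $1\le c_a\le M$ for $a\in A$. Then*
$$\min_\theta\sum_{a\in A}c_a\cos(2\pi a\theta)\le-\tfrac14\,n^{c/(M^3\log^2M)}.$$
*For real coefficients with $1\le|c_a|\le M$, the same holds with $M^6$ in place of $M^3$.*

The usual examples for Chowla's problem give an upper bound $O(\sqrt n)$, so the answer to Ruzsa's problem is $n^{\Theta(1)}$. Some dependence on $M$ is necessary: Belov and Konyagin [4] gave examples with $M\ll\log^3n$ and minimum at least $-O(\log^3n)$.

### Erdős–Szekeres products

For positive integers $a_1,\dots,a_n$ put
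$$\Pi(a_1,\dots,a_n)=\max_{|z|=1}\prod_{j=1}^n|1-z^{a_j}|.$$
Erdős and Szekeres [11] proved $\Pi\ge\sqrt{2n}$, and Tang [17] improved this to $2\sqrt n$. It is a long-standing problem to show that the minimum grows faster than every power of $n$; see [5].

Bourgain and Chang [7] studied distinct exponents. They constructed examples with $\log\Pi\le n^{1/2+o(1)}$ and proved strong lower bounds under additional hypotheses. To my knowledge, no general lower bound of larger order than $\sqrt n$ was known in this case either.

**Theorem 3.** *If $n$ is sufficiently large and $a_1,\dots,a_n$ are distinct, then*
$$\log\Pi(a_1,\dots,a_n)\ge\exp\left(c\Big(\frac{\log n}{\log\log n}\Big)^{1/6}\right).$$
*If instead no exponent occurs more than $(\log n)^{1/4}$ times, then $\log\Pi\ge\exp((\log n)^{1/30})$.*

We do not determine the order of $s(n)-n/3$ or the best exponent in Theorem 2. Theorem 3 does not cover unrestricted repetitions.

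### The underlying theorem

Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(\theta)=\exp(2\pi i\theta)$. For finitely supported $u:\mathbb Z\to\mathbb C$ and for $P\in L^1(\mathbb T)$, put
$$\hat u(\theta)=\sum_m u(m)e(m\theta),\qquad P^\vee(m)=\int_{\mathbb T}P(\theta)e(-m\theta)\,d\theta.$$
Call $G\in L^2(\mathbb T)$ an *$(L,M)$-majorant* of $h$ if
$$|\hat h|\le G\ \text{ a.e.},\qquad \int G\le L,\qquad |G^\vee(m)|\le M\quad\text{for all }m\ne0.$$

**Theorem 4.** *Let $2\le M\le L$. Suppose $h:\mathbb Z\to\{0\}\cup[1,M]$ has finite support of size $N\ge1$ and has an $(L,M)$-majorant. Then:*

*(a) $\log N\ll M^3(\log M)^2\log L$.*

*(b) If $h$ takes only the values $0,1,2$, then $\log N\ll M^2(\log M)(M+\log L)$.*

### Method

The starting point is the idea behind Yip's spectral recursion [19], which extends that of [13] to all Hadamard powers. One shifts the diagonal of a matrix to make it positive semidefinite and takes high entrywise powers. One then tests these on products of low complexity, where the large diagonal contributes little.

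Our matrix is $(G^\vee(x-y))_{x,y}$. Its diagonal is at most $L$, and its other entries have modulus at most $M$. Lemma 5 and Proposition 7 show that, against products of many translates of $h$, the function $G$ behaves as though its mass were $O(M)$ rather than $L$.

Yip uses the identity $A\circ A=A$ for adjacency matrices to keep the diagonal error from growing with the power. That identity is not available here, so we pay a power of $L$ for each factor. In exchange, the off-diagonal entries need only be bounded.

For Theorem 1, we use Bourgain's sieve while keeping the one-sided information. If $\max_\theta|A_\theta|\le n/3+\Delta$ with $\Delta\ge1$, this produces a majorant with $L\ll\Delta\log n$ and $M\ll\log L$.

Several other ideas are borrowed. Replacing a Fourier transform by its modulus, as in Lemma 5, follows Bedert [3]. Step 2 of Proposition 7 uses a classical complex Riesz product, and Step 3 is a form of the Croot–Sisask argument [8]. Finding dissociated sets among divisors, as in Lemma 9, goes back to Bourgain and Chang [7, §4].

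## 2. Standard tools

Put $\|u\|_A=\|\hat u\|_{L^1(\mathbb T)}$. This norm is translation invariant, and
$$\|u\|_\infty\le\|u\|_A,\qquad \|uv\|_A\le\|u\|_A\|v\|_A.$$

We use the following results. For the first two, see [18].

* **Balog–Szemerédi–Gowers.** Let $K\ge2$. If a finite set $S\subset\mathbb Z$ contains at least $|S|^3/K$ solutions of $x_1+x_2=x_3+x_4$, then some $B\subset S$ satisfies $|B|\ge K^{-O(1)}|S|$ and $|B-B|\le K^{O(1)}|B|$.
* **Plünnecke–Ruzsa.** If $|B-B|\le K|B|$, then $|3B-3B|\le K^6|B|$.
* **Rudin's inequality** [14, 18]. Call a finite set $\Lambda\subset\mathbb Z$ *dissociated* if it satisfies no nontrivial linear relation with coefficients in $\{-1,0,1\}$. For such a set, $\|\widehat{1_\Lambda}\|_q\ll\sqrt{q|\Lambda|}$ for all $q\ge2$.
* **Mertens' estimates.** For $x\ge3$,
$$\sum_{p\le x}\frac1p=\log\log x+O(1),\qquad \sum_{p\le x,\ p\equiv1\ (3)}\frac1p=\frac12\log\log x+O(1).$$

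## 3. Hadamard powers

In Sections 3 and 4, $h$ is as in Theorem 4, $G$ is its majorant, and $S$ is its support. Note that $\|h\|_A\le L$.

**Lemma 5.** *Let $|P|\le G$, let $\varphi:\mathbb Z\to\mathbb C$ be finitely supported, and let $r\ge1$ be an integer. Then*
$$\sum_m|P^\vee(m)|^{2r}|\varphi(m)|^2\le M^{2r}\|\varphi\|_2^2+L^{2r}\|\varphi\|_A^2.$$

*Proof.* Put $\xi=|\hat\varphi|$. The sequence $(P^\vee)^r\varphi$ consists of the Fourier coefficients of $P^{*r}*\hat\varphi$, where $P^{*r}$ is the $r$-fold convolution. Pointwise, $|P^{*r}*\hat\varphi|\le G^{*r}*\xi$. By Parseval, the sum is therefore at most
$$\|G^{*r}*\xi\|_2^2=\sum_m|G^\vee(m)|^{2r}|\xi^\vee(m)|^2.$$
The term $m=0$ is at most $L^{2r}\|\varphi\|_A^2$. The other terms total at most $M^{2r}\|\xi\|_2^2=M^{2r}\|\varphi\|_2^2$. ∎

We next localise to a part of $S$ with a small difference set.

**Lemma 6.** *There are a number $2\le K\le L^{O(1)}$ and a function $\psi\ge0$ with support $W\subset S$ such that*
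$$\|\psi\|_A\le K,\qquad \|\psi\|_2^2\ge N/K,\qquad |W-W|\le KN.$$

*Proof.* By Hölder's inequality,
$$\|\hat h\|_4^4\ge\|\hat h\|_2^6/\|\hat h\|_1^2\ge N^3/L^2.$$
Since $0\le h\le L$, the set $S$ contains at least $N^3/L^6$ additive quadruples. So there is $B\subset S$ with $|B|\ge L^{-O(1)}N$ and $|B-B|\le L^{O(1)}|B|$.

Let $v=|B|^{-1}1_{B-B}*1_B$. This function is nonnegative, equals $1$ on $B$, and is supported in $2B-B$. Cauchy–Schwarz and Parseval give $\|v\|_A\le(|B-B|/|B|)^{1/2}$.

Take $\psi=hv$. Then $\|\psi\|_A\le L^{O(1)}$ and $\|\psi\|_2^2\ge|B|$. Also $W-W\subset3B-3B$, so Plünnecke–Ruzsa gives the last bound. ∎

### Parameters

Let $H=\max h$ and put
$$R=8H,\qquad J=\lceil C_1M\rceil,\qquad \delta=R^{-J-1},\qquad k_0=\lceil C_2M^2\log M\rceil.$$
Here $C_1$ is a large absolute constant, and $C_2$ is large in terms of $C_1$. In particular, $k_0\ge J$.

Let $\nu$ be the probability measure $\psi^2/\|\psi\|_2^2$. For $y,z\in\mathbb Z$ put
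$$Y(y,z)=\{x:\ x+y\in S,\ x+z\notin S\}.$$
Call a probability measure $\mu$ *admissible* if it is $\nu$ conditioned on a set $Y=Y(y,z)$ with $\nu(Y)\ge\delta/2$. The measure $\nu$ is itself admissible: take $y=0$ and $z$ large.

For every admissible $\mu$ there is a function $\varphi\ge0$, supported in $W$, such that
$$\mu\le D\,\frac{\varphi^2}{\|\varphi\|_2^2},\qquad \|\varphi\|_A\le K_1,\qquad \|\varphi\|_2^2\ge N/K_1.\tag{1}$$
The choices depend on which part of Theorem 4 we are proving.

* In case (a), take $\varphi=\psi$, $D=2/\delta$ and $K_1=K$.
* In case (b), take $\varphi=\psi1_Y$, $D=1$ and $K_1=2L^6K/\delta$. Here $1_S=(3h-h^2)/2$ has $A$-norm at most $L^3$. Since $1_Y(x)=1_S(x+y)-1_S(x+y)1_S(x+z)$, we have $\|1_Y\|_A\le2L^6$, and (1) follows.

Put $r=1+\lceil k_0\log_2D\rceil$, so that $D^{k_0}\le2^r$. We will derive a contradiction from the assumption
$$N\ge2L^{2r}K_1^{4k_0}.\tag{2}$$

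This will prove Theorem 4. In case (a), $\log(1/\delta)\ll M\log M$, so $r\ll M^3\log^2M$, while $\log K_1\ll\log L$. In case (b), $r=1$ and $R\le16$, so $\log K_1\ll M+\log L$. In each case, the negation of (2) gives the asserted bound.

**We assume (2) until the end of Section 4.**

**Proposition 7.** *Let $\mu_1,\dots,\mu_k$ be admissible, with $1\le k\le k_0$, and put*
$$\sigma(\theta)=\Big(\sum_{j=1}^k|\hat\mu_j(\theta)|^2\Big)^{1/2}.$$
*Then*
$$\int G\min(1,\sigma)\le10M.\tag{3}$$
*Moreover, there is an integer $t\ne0$ with*
$$\int G\,(\sigma+\sigma^2)\,|1-e(t\theta)|^2\,d\theta\le160M.\tag{4}$$

*Proof.* Let $x_1,\dots,x_k$ be independent, with $x_j$ having law $\mu_j$. Put $\tau=(x_j-x_1)_{j\le k}$. This vector takes values in $\mathcal T=\{0\}\times(W-W)^{k-1}$, and $|\mathcal T|\le(K_1N)^{k-1}$. Define
$$\Gamma(\theta)=\mathbb E\,\big|\mathbb E[e(x_1\theta)\mid\tau]\big|.$$

*Step 1: $\int G\Gamma\le2M$.*

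For each value of $\tau$ of positive probability, choose $P_\tau$ with $|P_\tau|=G$ and
$$P_\tau(\theta)\,\mathbb E[e(-x_1\theta)\mid\tau]=G(\theta)\,\big|\mathbb E[e(x_1\theta)\mid\tau]\big|.$$
For the other $\tau\in\mathcal T$ put $P_\tau=G$. Then $\int G\Gamma=\mathbb E\,P_\tau^\vee(x_1)$.

Let $\varphi_j$ correspond to $\mu_j$ as in (1), and put
$$\Phi_\tau(m)=\prod_{j=1}^k\varphi_j(m+\tau_j),\qquad Z=\prod_{j=1}^k\|\varphi_j\|_2^2.$$
We have
$$\sum_{\tau\in\mathcal T}\|\Phi_\tau\|_2^2=Z,\qquad Z\ge(N/K_1)^k,\qquad \|\Phi_\tau\|_A\le K_1^k.$$
By Jensen's inequality, (1), Lemma 5 and (2),
$$\begin{aligned}
\Big(\int G\Gamma\Big)^{2r}
&\le\frac{D^k}{Z}\sum_{\tau\in\mathcal T}\sum_m|P_\tau^\vee(m)|^{2r}\Phi_\tau(m)^2\\
&\le2^r\Big(M^{2r}+\frac{L^{2r}K_1^{2k}|\mathcal T|}{Z}\Big)\\
&\le2^r\Big(M^{2r}+\frac{L^{2r}K_1^{4k}}{N}\Big)\le(2M)^{2r}.
\end{aligned}$$

*Step 2: $\Gamma\ge\frac15\min(1,\sigma)$ pointwise.*

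Fix $\theta$ with $\sigma=\sigma(\theta)>0$. Put
$$z_j=e(x_j\theta),\qquad a_j=\mathbb Ez_j=\hat\mu_j(\theta),\qquad b_j=\frac{\overline{a_j}}{\max(\sigma,\sigma^2)}.$$
Then $\sum|b_j|^2\le1$. The numbers $\gamma_j=a_jb_j$ are nonnegative, with sum $s=\min(1,\sigma)$. Define
$$Q(z_1,\dots,z_k)=\int_{\mathbb T}e(-u)\prod_{j=1}^k\Big(1+i\operatorname{Re}\big(e(u)b_jz_j\big)\Big)\,du.$$
For unimodular arguments, $|Q|\le\prod_j(1+|b_j|^2)^{1/2}<2$.

A change of variable gives $Q(\zeta z)=\zeta Q(z)$ whenever $|\zeta|=1$. Thus $Q(z)=z_1Q(z/z_1)$, and $Q(z/z_1)$ is a function of $\tau$. Conditioning on $\tau$ yields
$$|\mathbb EQ|\le2\Gamma(\theta).$$

On the other hand, independence gives
$$\mathbb EQ=\int_{\mathbb T}e(-u)\prod_j(1+i\gamma_j\cos2\pi u)\,du.$$
Expand the product by degree in the $\gamma_j$. Terms of even degree integrate to zero, and degree one contributes $is/2$. Each odd degree $l\ge3$ contributes at most $s^l/(2\,l!)$ in modulus, since $\int\cos^{l+1}(2\pi u)\,du\le1/2$. As $s\le1$,
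$$|\mathbb EQ|\ge\frac s2\big(1-(\sinh1-1)\big)\ge\frac{2s}5.$$
This proves Step 2, and (3) follows from Step 1.

*Step 3: proof of (4).*

Given $\tau$, let $(x_j')$ be a conditionally independent copy of $(x_j)$. Put $t=x_1'-x_1$, so that $x_j'=x_j+t$ for every $j$.

By (1), every atom of $\mu_j$ has mass at most $DK_1^3/N$. Hence, by (2),
$$\mathbb P(t=0)\le\sum_{\tau_0\in\mathcal T}\max_m\mathbb P(\tau=\tau_0,\ x_1=m)\le\frac{2^rK_1^{4k}}N\le\frac12.$$

Fix $\theta$ and put $V=\sum_j\overline{\hat\mu_j(\theta)}\,e(x_j\theta)$. By independence, $\mathbb EV=\sigma^2$ and $\mathbb E|V-\sigma^2|^2\le\sigma^2$. The corresponding sum for $(x_j')$ is $V'=e(t\theta)V$, and it has the same law as $V$. Since
$$\sigma^2(e(t\theta)-1)=e(t\theta)(\sigma^2-V)+(V'-\sigma^2),$$
we get $\sigma^2\,\mathbb E|1-e(t\theta)|^2\le4$. Together with the trivial bound $|1-e(t\theta)|^2\le4$, this gives
$$(\sigma+\sigma^2)\,\mathbb E|1-e(t\theta)|^2\le8\min(1,\sigma).$$

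By (3), the integral in (4) has expectation at most $80M$. Its expectation conditional on $t\ne0$ is therefore at most $160M$. ∎

## 4. Proof of Theorem 4

For $t\in\mathbb Z$ define
$$\beta(t)=\sup_{y\in\mathbb Z}\sum_x\nu(x)\,\big|1_S(x+y)-1_S(x+y+t)\big|.$$
We use three immediate properties.

* We have $\beta(0)=0$ and $\beta(t+t')\le\beta(t)+\beta(t')$.
* We have $\beta(t)=1$ for large $|t|$, because $\nu$ is supported in the finite set $S$.
* If $\beta(t)>\eta$, then $\nu(Y(y,z))>\eta/2$ for some $y,z$ with $z-y=\pm t$.

**Lemma 8.** *There is an integer $t\ne0$ with $\beta(t)\le\delta$.*

*Proof.* Suppose not. We construct admissible measures $\mu_1=\nu,\mu_2,\dots,\mu_{k_0}$. Write $\sigma_k=(\sum_{j\le k}|\hat\mu_j|^2)^{1/2}$.

Given $\mu_1,\dots,\mu_k$ with $k<k_0$, choose $t\ne0$ satisfying (4). Since $\beta(t)>\delta$, there are $y,z$ with $z-y=\pm t$ such that $\mu_{k+1}=\nu(\,\cdot\mid Y(y,z))$ is admissible. Put $a=|\hat\mu_{k+1}|$. As $h\ge1$ on $S$ and $h=0$ elsewhere, Fourier inversion gives
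$$1\le\sum_x\mu_{k+1}(x)\big(h(x+y)-h(x+z)\big)\le\int G\,a\,|1-e(t\theta)|\,d\theta.\tag{5}$$

Let $w=\sigma_k+\sigma_k^2+a$. Applying (3) to the single measure $\mu_{k+1}$ gives $\int Ga\le10M$. With (4), this yields
$$\int Gw\,|1-e(t\theta)|^2\,d\theta\le200M.$$
By (5) and Cauchy–Schwarz, with the convention $0/0=0$,
$$\int G\,\frac{a^2}{w}\ge\frac1{200M}.$$

We have $\sigma_{k+1}^2=\sigma_k^2+a^2$ and $a\le1$. Therefore
$$\log\frac{1+\sigma_{k+1}}{1+\sigma_k}\ge\frac{\sigma_{k+1}-\sigma_k}{1+\sigma_{k+1}}\ge\frac{a^2}{(2\sigma_k+a)(2+\sigma_k)}\ge\frac{a^2}{5w}.$$
Integrating against $G$ and summing over $k$ gives
$$\int G\log(1+\sigma_{k_0})\ge\frac{k_0-1}{1000M}.$$

However, $\sigma_{k_0}\le\sqrt{k_0}$, so $\log(1+\sigma_{k_0})\le(1+\log k_0)\min(1,\sigma_{k_0})$. By (3),
$$k_0-1\le10^4M^2(1+\log k_0).$$
This is false when $C_2$ is large enough. ∎

We now follow the multiples of this almost-period through $J$ scales. Each scale accounts for a constant amount of the mass bounded in (3).

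Fix $t$ as in Lemma 8. For $0\le i\le J$, let $q_i$ be the least positive integer with
$$\beta(q_it)>R^i\delta.$$
It exists because $R^J\delta<1$, and $q_i\ge2$.

Every integer $q\in[0,4(q_{i-1}-1)]$ is a sum of four integers in $[0,q_{i-1})$. For such $q$ we have $\beta(qt)\le4R^{i-1}\delta\le R^i\delta$. Thus
$$q_i>4(q_{i-1}-1)\ge2q_{i-1}\qquad(1\le i\le J).\tag{6}$$

For $1\le i\le J$, choose $y_i,z_i$ with $z_i-y_i=\pm q_it$ and $\nu(Y(y_i,z_i))>R^i\delta/2$. Let $\mu_i$ be $\nu$ conditioned on this set. It is admissible.

Let $x$ have law $\mu_i$, and let $0\le b<q_{i-1}$ be an integer. Since $\beta(bt)\le R^{i-1}\delta$, each of the events
$$x+y_i+bt\notin S,\qquad x+z_i+bt\in S$$
has probability at most $2/R$. Hence
$$\mathbb E\big[h(x+y_i+bt)-h(x+z_i+bt)\big]\ge1-\frac2R-\frac{2H}R\ge\frac12.$$
Averaging over $b$ and using Fourier inversion, we obtain
$$\frac12\le\int G(\theta)\,|\hat\mu_i(\theta)|\,\kappa_i(t\theta)\,d\theta,\tag{7}$$
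where
$$\kappa_i(\alpha)=|1-e(q_i\alpha)|\cdot\Big|\frac1{q_{i-1}}\sum_{b=0}^{q_{i-1}-1}e(b\alpha)\Big|.$$

Let $\|\alpha\|$ denote the distance from $\alpha$ to $\mathbb Z$. Then
$$\kappa_i(\alpha)\ll\min\Big(q_i\|\alpha\|,\ 1,\ \frac1{q_{i-1}\|\alpha\|}\Big).$$
By (6), the indices with $q_i\|\alpha\|\le1$ contribute $O(1)$ to $\sum_i\kappa_i(\alpha)$. So do the indices with $q_{i-1}\|\alpha\|>1$. At most one index remains. Thus $\sum_i\kappa_i(\alpha)\ll1$, with a constant independent of $\alpha$ and $J$.

Sum (7) over $i$ and apply (3) to $\mu_1,\dots,\mu_J$. This gives
$$J\ll\int G\max_i|\hat\mu_i|\le\int G\min\Big(1,\Big(\sum_i|\hat\mu_i|^2\Big)^{1/2}\Big)\le10M.$$
The implied constant does not depend on $C_1$, so this is a contradiction when $C_1$ is large enough. Therefore (2) is false, and Theorem 4 is proved. ∎

## 5. From a one-sided bound to a majorant

**Lemma 9.** *Let $n\ge3$, and let $a_1,\dots,a_n$ be positive integers, none occurring more than $H$ times. Put $h(m)=\#\{j:a_j=|m|\}$. Let $\chi:\mathbb N\to\{-1,0,1\}$ be completely multiplicative with $\chi(1)=1$. Suppose that the $L^2$ function*
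$$F(\theta)=\sum_{k\ge1}\frac{\chi(k)}k\,\hat h(k\theta)$$
*satisfies $F\ge-\Delta$ a.e., where $\Delta\ge1$. Then $h$ has an $(L,M)$-majorant with*
$$L=C\Delta\log n,\qquad M=CH\exp\Big(2\sum_{p\le L,\ \chi(p)=1}\frac1p\Big),$$
*where $C\ge3$ is an absolute constant.*

*Proof.* Let $P_+$ and $P_-$ be the products of the primes $p\le n^2$ with $\chi(p)=1$ and $\chi(p)=-1$, respectively. Let $\omega(d)$ be the number of prime factors of $d$.

*The sieve.* For $d\mid P_-$ we have $\chi(d)=(-1)^{\omega(d)}$. So inclusion–exclusion removes these primes using only positive weights:
$$F_1(\theta):=\sum_{d\mid P_-}\frac{F(d\theta)}d=\sum_{(k,P_-)=1}\frac{\chi(k)}k\hat h(k\theta).$$
Hence $F_1\ge-\Delta_1$, where $\Delta_1=\Delta\prod_{p\mid P_-}(1+1/p)$. It follows that $|F_1|\le F_1+2\Delta_1$.

A second inclusion–exclusion gives
$$\sum_{d\mid P_+}\frac{(-1)^{\omega(d)}}dF_1(d\theta)=\sum_{(k,P_-P_+)=1}\frac{\chi(k)}k\hat h(k\theta)=\hat h(\theta)+U(\theta),$$
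where only terms with $k>n^2$ contribute to $U$. Since $\hat h(\theta)=\sum_j2\cos(2\pi a_j\theta)$, the triangle inequality in $j$ and Parseval give
$$\|U\|_2\le n\Big(2\sum_{k>n^2}k^{-2}\Big)^{1/2}\le2.$$

Define
$$G(\theta)=\sum_{d\mid P_+}\frac{F_1(d\theta)+2\Delta_1}d+|U(\theta)|.$$
Then $G\in L^2$ and $|\hat h|\le G$. As $F_1$ has mean zero,
$$\int G\le2\Delta\prod_{p\le n^2}(1+1/p)+2\le L$$
when $C$ is large enough.

*The nonzero coefficients.* Fix $m\ne0$, and set $h=0$ at non-integers. Writing $d_2$ for the divisor function, we have
$$|G^\vee(m)|\le2+\sum_{(k,P_-)=1,\ \chi(k)\ne0}\frac{d_2(k)}k\,h(m/k).$$
The terms with $k>n^2$ contribute at most $2$, because $d_2(k)\le2\sqrt k$ and $\sum_{k\ge1}h(m/k)\le n$.

Let $\mathcal K$ be the set of $k\le n^2$ giving a nonzero term. Let $\mathcal P$ be the set of primes dividing some member of $\mathcal K$. Every $p\in\mathcal P$ has $\chi(p)=1$, and
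$$|G^\vee(m)|\le4+H\prod_{p\in\mathcal P}(1-1/p)^{-2}\ll H\exp\Big(2\sum_{p\in\mathcal P}\frac1p\Big).\tag{8}$$

*Few primes occur.* We first recall a standard bound for dissociated sets; compare [2, §5]. Let $\Lambda\subset\operatorname{supp}h$ be dissociated, and put $q=2+\log n$. By the inequalities of Hölder and Rudin,
$$|\Lambda|\le\int\hat h\,\overline{\widehat{1_\Lambda}}\le L^{1-1/q}(2n)^{1/q}\|\widehat{1_\Lambda}\|_q\ll L\sqrt{|\Lambda|\log n}.$$
So $|\Lambda|\ll L^2\log n$.

Choose $k_1,\dots,k_v\in\mathcal K$ successively, for as long as possible, so that each $k_j$ has a prime factor $p_j$ dividing none of its predecessors. When the process stops, every prime of $\mathcal P$ divides $k_1\cdots k_v$.

The set $\{m/k_1,\dots,m/k_v\}\subset\operatorname{supp}h$ is dissociated. Indeed, suppose $\sum_j\varepsilon_j/k_j=0$ with $\varepsilon_j\in\{-1,0,1\}$ not all zero, and let $j$ be the last index with $\varepsilon_j\ne0$. Then $\varepsilon_j/k_j$ is the only term of negative $p_j$-adic valuation, which is impossible.

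Thus $v\ll L^2\log n$. Each $k_j$ has $O(\log n)$ prime factors, so $|\mathcal P|\ll L^2\log^2n\le L^4$.

The primes of $\mathcal P$ exceeding $L^4$ therefore have reciprocal sum $O(1)$. By Mertens' estimate, so do the primes in $(L,L^4]$. Hence
$$\sum_{p\in\mathcal P}\frac1p\le\sum_{p\le L,\ \chi(p)=1}\frac1p+O(1).$$
None of the implied constants depends on $C$. Substituting in (8) proves the lemma. ∎

## 6. Proofs of Theorems 1–3

In Lemma 9 we always have $M\ge\max(2,H)$. When applying Theorem 4, we may replace $L$ by $\max(L,M)$. In the applications below this changes $\log L$ by at most a constant factor.

**Proof of Theorem 1.** Let $a_1,\dots,a_n$ be the absolute values of the elements of $A$. The function $h$ of Lemma 9 takes values in $\{0,1,2\}$, and its support has at least $n$ elements.

Let $\chi$ be the nonprincipal character modulo $3$. In $L^2(\mathbb T)$,
$$1_{(1/3,2/3)}(x)=\frac13-\frac{\sqrt3}\pi\sum_{k\ge1}\frac{\chi(k)}k\cos(2\pi kx).$$
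Therefore
$$|A_\theta|=\frac n3-\frac{\sqrt3}{2\pi}F(\theta)\quad\text{a.e.}$$
Put $X=\max_\theta|A_\theta|-n/3\ge0$. Then $F\ge-(4X+1)$ a.e.

Lemma 9 and Mertens' estimate give a majorant with
$$L\asymp(X+1)\log n,\qquad M\ll\log L.$$
By Theorem 4(b),
$$\log n\ll(\log L)^3\log\log L.$$
Thus $\log L\gg(\log n/\log\log n)^{1/3}$. Since $\log(X+1)=\log L-\log\log n+O(1)$, the theorem follows. ∎

**Proof of Theorem 2.** Let $-\Delta$ be the minimum in question. Put $h(\pm a)=c_a$ for $a\in A$, and $h=0$ elsewhere. The function $\hat h+2\Delta$ is nonnegative and has mean $2\Delta$, so $|c_a|\le2\Delta$ for all $a$.

Let $M_0=\max(2,\max_a|c_a|)$. Then $M_0\le\min(M,4\Delta)$, and $G=\hat h+4\Delta$ is a $(4\Delta,M_0)$-majorant of $h$. For positive coefficients, Theorem 4(a) gives
$$\log(2n)\ll M^3(\log M)^2\log(4\Delta),$$
which is the first assertion.

For coefficients of either sign, apply Theorem 4(a) to $h^2$. It takes values in $\{0\}\cup[1,M_0^2]$ and has the $((4\Delta)^2,M_0^2)$-majorant $G*G$. ∎

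**Proof of Theorem 3.** Take $\chi\equiv1$ in Lemma 9. Then
$$F(\theta)=-2\sum_j\log|1-e(a_j\theta)|\ge-2\log\Pi\quad\text{a.e.}$$
Let $H$ be the largest multiplicity. We obtain a majorant with
$$L\asymp(1+\log\Pi)\log n,\qquad M\ll H\log^2L.$$

If $H=1$, Theorem 4(b) gives $\log n\ll(\log L)^6\log\log L$. The first assertion follows as in Theorem 1.

Now suppose $H\le(\log n)^{1/4}$. We may assume $L\le n$, since otherwise the conclusion is immediate. Then $\log M\ll\log\log n$. The support of $h$ has at least $n/H$ elements, so Theorem 4(a) gives
$$\log n\ll(\log n)^{3/4}(\log L)^7(\log\log n)^2.$$
Hence $\log L\ge(\log n)^{1/29}$ for large $n$, and the second assertion follows. ∎
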